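# On the Fundamental Limits of Selection in Explorable Heaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In explorable heap selection, posed by Karp, Saks and Wigderson in 1986 as a model of branch-and-bound, an explorer must find the $n$-th smallest key of an infinite binary heap and pays for every edge it crosses. Their deterministic strategy makes $n\exp(O(\sqrt{\log n}))$ moves. Borst, Dadush, Huiberts and Kashaev later achieved $O(n\log^3 n)$ expected moves with randomization, leaving open whether a deterministic strategy can be nearly linear. We show that it can: $O(n\log^3 n)$ moves and $O(\log^2 n)$ words of memory suffice. We also reduce the randomized cost to $O(n\log n)$ with $O(\log n)$ words, which is optimal for that memory up to a factor $O(\log\log n)$. Finally, we prove that every deterministic strategy needs $\Omega(n\log n/\log\log n)$ moves, even with unlimited memory. Both strategies resemble an argument used by Soni and Haupt for tree-sparse signals: fix a rooted subtree and reduce the task to a search on its boundary.

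**Index Terms.** Adaptive search, branch-and-bound, heap selection, lower bounds, quantile summaries, tree sparsity.

## I. Introduction

Many search procedures work on a tree that is too large to store, and they pay for moving from one part of it to another. Branch-and-bound is the standard example. Its nodes carry bounds that increase along every branch, and only the nodes whose bounds lie below the optimum have to be expanded.

Karp, Saks and Wigderson [2] isolated the following task. An explorer stands at the root of a binary heap, can move only along edges, and must report the $n$-th smallest key. If jumps between discovered nodes are free, $O(n)$ operations suffice [4]. When travel is charged, visiting the keys in increasing order can take on the order of $n^2$ moves.

The strategies of [2] make $n\exp(O(\sqrt{\log n}))$ moves. Borst, Dadush, Huiberts and Kashaev [3] brought the randomized cost down to $O(n\log^3 n)$. As far as we know, the deterministic bound has not been improved since 1986. Our main aim is to show that nearly linear cost needs no randomness. We also show that linear cost is impossible for deterministic strategies.

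### A. Threshold Exploration of Rooted Subtrees

A related search appears in the work of Soni and Haupt [1] on signals whose support is a rooted connected subtree. Their sensing procedure begins at the root and examines the children of a node only if that node passes a threshold test. A support of size $k$ has at most $k+1$ boundary nodes, so $2k+1$ tests suffice, however large the ambient tree is. Their lower bounds fix a subtree and reduce recovery to finding the one boundary node at which it continues.

The $n$ smallest keys of a heap form such a subtree, but the threshold that defines it is unknown. Let $H_v$ consist of a node $v$ and its descendants, and let $\kappa_v(i)$ be the $i$-th smallest key in $H_v$. Define

$$T_v(\tau)=\{u\in H_v:\ \mathrm{key}(u)\le\tau\},\qquad r_v(\tau)=|T_v(\tau)|.$$

The rank $r_v(\tau)$ may be infinite. The *boundary* $N(T_v(\tau))$ is the set of nodes outside $T_v(\tau)$ whose parent is inside. If $T_v(\tau)$ is empty, its boundary is $\{v\}$. Throughout, a key is "below" a threshold if it is strictly smaller.

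The noiseless form of the procedure in [1] gives two standard tools, proved in the Appendix.

**Lemma I.1.** *Given $v$, $\tau$ and an integer $c$, one can compute $\min\{r_v(\tau),c\}$ with $O(1+\min\{r_v(\tau),c\})$ moves and $O(1)$ words. If $r_v(\tau)=k<\infty$, the boundary has $k+1$ nodes, and $T_v(\tau)$ and its boundary can be traversed with $O(k+1)$ moves and $O(1)$ words. The same holds with a strict threshold.*

**Corollary I.1.** *If at most $t$ keys of $H_v$ lie below $U$, the one with any prescribed rank can be found with $O(t\log 2t)$ moves. This holds deterministically with $O(\log 2t)$ words, and in expectation with $O(1)$ words.*

Testing a threshold is therefore cheap. The difficulty is to produce thresholds worth testing.

### B. Problem Statement

*1) Heap Model:* The nodes of the infinite rooted binary tree carry distinct real keys, and each key exceeds that of its parent. The heap is fixed before any random choices are made.

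*2) Search Strategies:* The explorer starts at the root and can read the key at its position. A *move* takes it to a child or to the parent. A *word* of memory holds one key or an $O(\log n)$-bit integer, and the explorer cannot write on the tree. Our strategies only compare keys, while our lower bound allows arbitrary computation on them.

*3) The Selection Task:* Given $n$, the explorer must output the $n$-th smallest key. Its *cost* is the number of moves. A randomized strategy must always be correct, and its cost is measured in expectation.

### C. Summary of Our Contributions

The first result answers the deterministic question.

**Theorem I.1.** *There is a deterministic strategy that uses $O(n\log^3 n)$ moves and $O(\log^2 n)$ words.*

This improves both the cost and the memory of the deterministic strategy in [2]. The second result removes two logarithmic factors from the bound of [3].

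**Theorem I.2.** *There is a randomized strategy that uses $O(n\log n)$ expected moves and $O(\log n)$ words.*

With $O(\log n)$ words, $\Omega(n\log n/\log\log n)$ expected moves are necessary [3]. That bound depends on the memory restriction. The third result does not.

**Theorem I.3.** *Every deterministic strategy, whatever its memory, makes $\Omega(n\log n/\log\log n)$ moves on some heap.*

**Table I.** Moves required, with memory in parentheses.

| | Earlier work | This paper |
|---|---|---|
| Deterministic upper bound | $n\,e^{O(\sqrt{\log n})}$ ($O(\log^{2.5}n)$) [2] | $O(n\log^3n)$ ($O(\log^2 n)$) |
| Randomized upper bound | $O(n\log^3 n)$ ($O(\log n)$) [3] | $O(n\log n)$ ($O(\log n)$) |
| Deterministic lower bound, unlimited memory | $\Omega(n)$ | $\Omega(n\log n/\log\log n)$ |

### D. Relations to Existing Works

The work [1] concerns noisy support recovery and does not consider travel or memory. Our strategies resemble its boundary reduction, but use none of its statistical theorems. Threshold traversal was also used for heaps, earlier, in [2].

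The closest work is [3]. From it we take the scheme of extending a known subtree by recursive calls at its boundary while keeping one good and one bad threshold. The use of a random branch to settle other branches also comes from there, and is related to Chan's optimization technique [9]. Resolving many candidates by one binary search is the idea behind parametric search [8]. Growing prefixes of sorted lists geometrically goes back to [7], and selection in repeated passes to [6]. We use the quantile summary of [5] as a black box.

The new ingredients are the following.

- For Theorem I.1, a schedule in which each recursive call may waste an amount of work matched to the drop in problem size.
- For Theorem I.2, a certificate that a single branch dominates, which is passed up the recursion.
- For Theorem I.3, an adversary that can make the explorer's most recent work useless.

### E. Organization

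Section II proves the three theorems. Section III discusses a consequence for branch-and-bound and the gaps that remain. The results are asymptotic, and we report no experiments. Auxiliary proofs are in the Appendix.

## II. Proofs of Main Results

Logarithms are to base two. We assume $n\ge4$ and put $\lambda=\lceil\log n\rceil$, which stays fixed inside recursive calls. Every subroutine starts and ends at the root of the subtree on which it is called.

### A. Proof of Theorem I.1

We use the following form of a result of Greenwald and Khanna [5].

**Lemma II.1 (Greenwald and Khanna).** *For $\varepsilon\in(0,1)$, a deterministic comparison-based algorithm can read a sequence of at most $M$ distinct keys once, using $O(\varepsilon^{-1}\log(2+\varepsilon M))$ words, and retain a subset of them with this property: an open interval containing no retained key contains at most an $\varepsilon$ fraction of the sequence.*

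Their summary answers each rank query with a retained key, with error at most $\varepsilon/2$ times the length of the sequence. Querying the middle of a run of unretained keys gives the form above.

Set

$$h=\lceil\tfrac12\log\lambda\rceil,\qquad K=2^h,\qquad P=\lambda h^2,$$

so that $h\le\sqrt\lambda$ and $K\le2\sqrt\lambda$. We construct a procedure $\mathrm{Extend}(v,L,t)$ that returns $\kappa_v(t)$ whenever $k=r_v(L)<t\le n$.

If $t-k=1$ or $t<K$, the procedure replaces $L$ by the smallest boundary key $t-k$ times, at cost $O(t(t-k))$. Otherwise it proceeds in *steps*. Each step raises the current rank $k$ by

$$d=\min\{\lfloor t/K\rfloor,\ t-k\}.$$

*1) A Single Step:* Fix the boundary $N(T_v(L))$ as it is at the start of the step, and call its $k+1\le t$ members *roots*. Storing the initial threshold lets us traverse the roots whenever needed.

A threshold $\tau$ is *good* if $r_v(\tau)\le k+d$, and *bad* otherwise. This can be tested in $O(t)$ moves. We keep a good threshold $L$, which only increases, and a bad threshold $U$, which starts at $\infty$ and only decreases. For a root $u$ let $c_u=r_u(L)$. Then $\sum_u c_u\le d$. If some $c_u$ reaches $d$, then $L=\kappa_v(k+d)$ and the step ends.

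For $1\le m\le d$, let the *class* $J(m)$ be the largest $J\in\{h,2h,4h,\dots\}$ with $m2^J\le t$. Thus

$$t/4^{J(m)}<m\le t/2^{J(m)}.\tag{1}$$

Put $\varepsilon(m)=J(m)/(10\lambda)$. This is nonincreasing in $m$ and lies between $\varepsilon_0=h/(10\lambda)$ and $1/10$.

Starting from $d$, apply the map $m\mapsto m-\lceil\varepsilon(m)m\rceil$ until $0$ is reached. List the resulting *milestones* as $0=m_0<m_1<\dots$, the last being $d$. Write $\varepsilon_i=\varepsilon(m_i)$ and $\delta_i=m_i-m_{i-1}$ for $i\ge1$. Then $m_1=1$, and

$$m_i\le2m_{i-1}+1,\qquad \delta_i\ge\varepsilon_im_i,\qquad \delta_i\ge2\ \Rightarrow\ m_{i-1}\ge(1-2\varepsilon_i)m_i.\tag{2}$$

There are $O(h)$ classes, and by (1) each contains $O(\lambda)$ milestones. Milestones are recomputed when needed, so they take no storage.

The *level* of a root $u$ is the index $i$ with $m_{i-1}\le c_u<m_i$, and its class is that of $m_i$. The root is *open* if $\kappa_u(m_i)<U$, and *closed* otherwise. Levels only rise and $U$ only falls, so a closed root stays closed.

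Deciding whether $u$ is open needs no recursion: we count its keys below $U$ and stop at $m_i\le2c_u+1$. Hence the level and status of all roots can be determined along one traversal of cost $O(t)$.

While some root is open, we perform the following *pass*.

1. Find the lowest level $\ell$ of an open root. Let $J$ be its class and $\varepsilon=J/(10\lambda)$.
2. Traverse the roots. At each open root $u$ of class $J$ and level $i\le\ell+2J+3$, *evaluate* $\kappa_u(m_i)$ by calling $\mathrm{Extend}(u,L,m_i)$. Feed the result to a summary with parameter $\varepsilon$, using a separate summary for each level.
3. Binary search among all retained keys, raising $L$ to each good key tested and lowering $U$ to each bad one, until $(L,U)$ contains no retained key.

Once all roots are closed, each root $u$ has at most $2c_u$ keys below $U$, by (2). So $H_v$ has at most $k+2d\le2t$ keys below $U$. These include $\kappa_v(k+d)$, because $U$ is bad. Corollary I.1 then completes the step.

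*2) Counting Passes:* At the start of a pass there are at most $3\cdot4^J$ open roots. Indeed, if $\ell\ge2$, every open root has $c_u\ge m_{\ell-1}\ge m_\ell/3>t/(3\cdot4^J)$. If $\ell=1$, then (1) gives $t<4^J$.

Each summary therefore takes $O(J/\varepsilon)=O(\lambda)$ words, and the pass stores $O(J\lambda)$ words in all. The binary search makes $O(h)$ tests.

Call an evaluation *decisive* if its result lies outside $(L,U)$ at the end of the pass. A decisive evaluation raises the level of its root or closes it. By Lemma II.1, at least a $1-\varepsilon$ fraction of the evaluations at each level are decisive.

Let $\Phi$ be the sum of $2^{-\mathrm{level}(u)}$ over the open roots of class $J$. The roots not evaluated contribute at most $3\cdot4^J2^{-\ell-2J-4}\le\Phi/4$. The evaluated roots lose at least a fraction $(1-\varepsilon)/2\ge0.45$ of their contribution. So each pass reduces $\Phi$ by at least one third.

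No open root has a level below those of class $J$, so no root can enter this class. The class spans $O(\lambda)$ levels and holds at most $t\le 2^\lambda$ roots, so it has no open root left after $O(\lambda)$ passes. A step therefore has $O(\lambda h)$ passes.

An evaluation with $\delta_i=1$ costs $O(m_i)$, and these total $O(t)$ in a pass. Consequently there is an absolute constant $C$ such that a step costs at most $CtP$, apart from its evaluations with $\delta_i\ge2$. We take $C$ large enough that $CtP$ also covers the cases $t-k=1$ and $t<K$.

*3) The Recursive Cost:* Let $F(t)=100C\lambda^3t^{1/\lambda}$. We prove by induction on $t$ that

$$\text{cost of }\mathrm{Extend}(v,L,t)\ \le\ \big(t-r_v(L)\big)F(t)+CtP.\tag{3}$$

Since $2^{-x}\le1-x/2$ on $[0,1]$, (1) gives $F(m_i)\le(1-5\varepsilon_i)F(t)$. Also $CP/\varepsilon_i^2\le CP/\varepsilon_0^2=100C\lambda^3\le F(t)$. By induction and (2), an evaluation at level $i$ costs at most

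$$\delta_iF(m_i)+Cm_iP\ \le\ \delta_i\big(F(m_i)+CP/\varepsilon_i\big)\ \le\ (1-4\varepsilon_i)\,\delta_iF(t).$$

Spread the cost of all evaluations at level $i$ evenly over the decisive ones. Each receives at most

$$\frac{1-4\varepsilon_i}{1-\varepsilon_i}\,\delta_iF(t)\ \le\ (1-3\varepsilon_i)\,\delta_iF(t).$$

Let $g_u$ be the number of good keys in $H_u$, so that $\sum_ug_u=d$. A root $u$ has at most one decisive evaluation per level. Suppose it has one at a level with $\delta_i\ge2$, and let $j$ be the highest such level. Then $g_u\ge m_{j-1}\ge(1-2\varepsilon_j)m_j$. Since $\varepsilon_i\ge\varepsilon_j$ for $1\le i\le j$, the total that $u$ receives from levels with $\delta_i\ge2$ is at most

$$(1-3\varepsilon_j)\,m_jF(t)\ \le\ \frac{1-3\varepsilon_j}{1-2\varepsilon_j}\,g_uF(t)\ \le\ (1-\varepsilon_0)\,g_uF(t).$$

Summing over the roots, the step costs at most $(1-\varepsilon_0)dF(t)+CtP$.

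Every step except possibly the last has $t\le2Kd$. For such a step,

$$CtP\ \le\ 4C\lambda^{3/2}h^2d\ \le\ 4C\lambda^2hd\ \le\ \varepsilon_0\,dF(t),$$

so its cost is at most $dF(t)$. Adding the steps proves (3).

*4) Putting the Results Together:* Call $\mathrm{Extend}$ at the root of the heap, with $L$ equal to its key and $t=n$. Since $n^{1/\lambda}\le2$, (3) bounds the cost by $O(n\lambda^3)$.

A call that is waiting for an evaluation of class $J$ holds $O(J\lambda)$ words. By (1), the target of that evaluation is smaller than its own by a factor of at least $2^J$. The values of $J$ along the call stack therefore sum to at most $\lambda$. The innermost call holds $O(\lambda^2)$ words, so the total memory is $O(\lambda^2)$. ∎

### B. Proof of Theorem I.2

If two branches both contain many of the next keys, recursing on a random one gives progress in the other for free. That saving pays for a search of the whole boundary. If only one branch matters there is no saving, so we avoid the search by keeping a certificate for that branch. We have not optimized the constants, which are very large.

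We define two procedures, $\mathrm{Advance}(v,t)$ and $\mathrm{Select}(v,t)$. Put $t'=\lfloor t/1000\rfloor$. For a parameter $q$, put

$$s_r=10^{4(201-r)}q\qquad(2\le r\le200).$$

Let $q$ be the largest power of two with $400s_2\le t'$. For $t$ above an absolute constant $t_0$, we have $q\ge1$ and $q=\Omega(t)$.

In this proof, a threshold $\tau$ is *good* if $r_v(\tau)\le20t$, and *bad* otherwise. The state consists of a good threshold $L$, its rank $k=r_v(L)$, and possibly a *funnel*. A funnel is a pair $(w,U)$ such that

- $w\in N(T_v(L))$,
- $U$ is bad, and
- at most $2k$ keys of $H_v\setminus H_w$ lie below $U$.

Both procedures start with $L=-\infty$ and the funnel $(v,\infty)$. They repeatedly perform a *descent* if there is a funnel, and a *round* if there is not. They differ only in when they stop.

$\mathrm{Select}$ stops as soon as $k\ge t$. It then finds and returns $\kappa_v(t)$ by Corollary I.1.

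$\mathrm{Advance}$ stops when it has a funnel and $k\ge t$, or has no funnel and $k\ge10t$. It returns its state. We will see that a state with a funnel always has $k\le10t$. Define the *value* of the output by

$$X=\begin{cases}k&\text{with a funnel, where } t\le k\le10t,\\ 9t&\text{without one, where } 10t\le k\le20t.\end{cases}$$

For $t\le t_0$, both procedures repeatedly take the smallest boundary key, at constant cost. In this case $\mathrm{Advance}$ returns $L=\kappa_v(10t)$ and no funnel.

Let $f(t)=A(\lambda+\log t)$ for a sufficiently large absolute constant $A$. We prove by induction on $t\le n$ that

$$\mathbb E[\text{cost of Advance}]\le f(t)\,\mathbb EX,\qquad \mathbb E[\text{cost of Select}]\le1.1\,t\,f(t).\tag{4}$$

This is clear for $t\le t_0$. For larger $t$ we assign a *charge* to each descent and each round. We show that, given the past, its expected cost is at most $f(t)$ times its expected charge.

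*1) Descents:* Here there is a funnel $(w,U)$, and $k<t$. Move to $w$ and call $\mathrm{Advance}(w,t')$. It returns a threshold $L'$ of rank $k'=r_w(L')\le20t'$, and possibly a funnel $(w',U')$. Let $X'$ be the value of this output.

Since $U$ is bad, $H_w$ has at least $20t-2k>20t'$ keys below $U$. Hence $L<L'<U$, and

$$k+k'\ \le\ r_v(L')\ \le\ 2k+k'\ \le\ 10t.$$

There are three cases.

- **No funnel is returned.** Set $L=L'$ and drop the funnel. The rank rises by at least $10t'=X'+t'$.
- **A funnel is returned and $\min\{U,U'\}$ is bad.** Set $L=L'$ and take the funnel $(w',\min\{U,U'\})$. It is valid, because at most $2k+2k'\le 2r_v(L')$ keys of $H_v\setminus H_{w'}$ lie below its threshold. The rank rises by at least $k'=X'$.
- **A funnel is returned and $\min\{U,U'\}$ is good.** The minimum is then $U'$. Set $L=U'$ and drop the funnel. The rank rises by at least $r_w(U')>20t'\ge X'+t'$.

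The charge of a descent is $X'$. Its expected cost is at most $f(t')\,\mathbb EX'+O(t)$. Since $X'\ge t'=\Omega(t)$ and $f(t)-f(t')\ge A$, this is at most $f(t)\,\mathbb EX'$.

*2) Rounds:* Here there is no funnel, and $t'\le k<10t$. Call the nodes of $N(T_v(L))$ roots, and set $U=\infty$. A round ends in one of two ways.

- It raises $L$ to a good key and gains at least a specified amount $p\le t'$ in rank. The charge is $3p/4$.
- It leaves $L$ unchanged and creates a funnel. The charge is $t'$.

**First phase.** Let $D_s$ be the set of keys below $U$ that are among the $s$ smallest in $H_u$ for some root $u$. For $s=1,2,4,\dots,q$ in turn, repeat the following while $|D_s|>200q$:

1. Draw a uniformly random key $\theta\in D_s$.
2. If $\theta$ is bad, set $U=\theta$.
3. If $\theta$ is good and $r_v(\theta)\ge k+100q$, set $L=\theta$ and end the round with $p=100q$.

To draw $\theta$, count the contribution of each root to $D_s$ by Lemma I.1. Choose a uniform pair $(u,j)$, where $j$ ranges from $1$ to the contribution of $u$. Then call $\mathrm{Select}(u,j)$, or simply read the key of $u$ when $s=1$. Apart from this call, a trial costs $O(t+|D_s|)$ moves.

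With probability at least $1/5$, the position of $\theta$ in the sorted order of $D_s$ lies between $|D_s|/2$ and $3|D_s|/4$. Such a trial either ends the round or shrinks $D_s$ to at most $3/4$ of its size.

For $s=1$ we have $|D_1|\le10t$, so $O(\lambda)$ trials suffice in expectation. Each later value of $s$ starts with $|D_s|\le2|D_{s/2}|\le400q$. Three shrinkings then suffice, and they take at most $15$ trials in expectation. The ranks requested from $\mathrm{Select}$ in this phase therefore have expected sum at most $30q$. All other work costs $O(t\lambda)$ in expectation.

**Second phase.** Call a root *active* if it has at least $q$ keys below $U$ at the end of the first phase. There are at most $200$ active roots. The other roots together have at most $200q$ keys below $U$. While the number $r$ of active roots is at least two:

1. Choose a uniformly random active root $u$ and compute $\theta=\mathrm{Select}(u,s_r)$. Let $i$ be the position of $\theta$ among the $s_r$-th smallest keys of the $r$ active roots. It is uniform on $\{1,\dots,r\}$.
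2. If $\theta$ is good, set $L=\theta$ and end the round with $p=is_r$. This gain is attained because $i$ roots each have at least $s_r$ keys not exceeding $\theta$.
3. Otherwise set $U=\min\{U,\theta\}$ and deactivate every root with fewer than $s_r$ keys below $\theta$. Exactly $i-1$ roots remain active.

If at most one active root remains, let $w$ be that root, or any root if none remains. The number of keys below $U$ in $H_v\setminus H_w$ is at most

$$k+200q+200s_2\ \le\ k+t'\ \le\ 2k.$$

So $(w,U)$ is a funnel, and the round ends. Apart from calls to $\mathrm{Select}$, this phase costs $O(t)$.

**Expected cost.** Let $V(r)$ be the infimum, over second-phase states with $r$ active roots, of

$$\mathbb E\big[\text{charge}-1.1\times(\text{sum of the ranks requested from then on})\big].$$

Then $V(0)=V(1)=t'$. We claim that $V(r)\ge s_r/40$ for $2\le r\le200$.

Assume the claim for fewer than $r$ roots. For every $i\le r$ we then have $V(i-1)\ge250s_r\ge\frac34is_r$. Whether or not $\theta$ is good, outcome $i$ is thus worth at least $\frac34is_r$ before the current request is subtracted. Hence

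$$V(r)\ \ge\ \frac34\cdot\frac{r+1}{2}\,s_r-1.1\,s_r\ \ge\ \frac{s_r}{40},$$

which proves the claim.

In particular $V(r)\ge250q$ for all $r$, while a round that ends in the first phase has charge $75q$. Let $M$ be the sum of all ranks requested in the round. Then

$$\mathbb E[\text{charge}-1.1M]\ \ge\ 75q-33q\ \ge\ 40q.$$

By induction, the expected cost of the round is at most $1.1f(t)\,\mathbb EM+O(t\lambda)$. Since $q=\Omega(t)$, the last term is at most $40qf(t)$ for large $A$. So the expected cost is at most $f(t)$ times the expected charge.

*3) Putting the Results Together:* Every iteration raises $k$, except for rounds that create a funnel, and no two of those are consecutive. The number of iterations is therefore bounded. It follows that their expected total cost is at most $f(t)$ times their expected total charge.

The total charge never exceeds $k$. To see this, note that descents and rounds that raise $L$ are charged at most their gain in rank. A descent that drops the funnel gains at least $t'$ more than its charge, which covers the round that next creates a funnel.

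Each single charge is at most $10t'\le t/100$. So when $k$ first reaches or exceeds $t$, the total charge is at most $1.01t$. This gives three conclusions.

- $\mathrm{Select}$ has expected cost at most $1.01\,tf(t)+O(t\lambda)\le1.1\,tf(t)$.
- If $\mathrm{Advance}$ returns a funnel, its total charge is at most $k=X$.
- If $\mathrm{Advance}$ returns no funnel, then every iteration begun with $k\ge t$ was a round that raised $L$. The amounts $p$ of these rounds sum to at most $9t+t'$. The total charge is at most $1.01t+\frac34(9t+t')\le9t=X$.

This proves (4). Calling $\mathrm{Select}$ at the root with $t=n$ costs $O(n\lambda)$ in expectation. Each call stores $O(1)$ words, since active roots are identified by their keys. Its recursive calls have targets at most $t/1000$. The memory is therefore $O(\log n)$. ∎

### C. Proof of Theorem I.3

We build the heap while the strategy runs. The explorer is offered two distant branches. If it alternates between them, it pays for the travel. If it stays in one for long, the small keys are continued in the other, and its recent work is wasted.

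*1) The Adversary:* When a node is first visited, we announce the keys of both its children. This can only help the explorer. Each announced node is *live* or *dead*, and every live key is smaller than every dead key. Certain live, unvisited nodes are designated *tips*. Initially the root is a tip with key $0$.

When a tip is visited, one or both of its children are made live. Each receives a key that is larger than all live keys, but smaller than $1$ and than all dead keys. Every other announced child is dead, and receives a key larger than $1$ and than all keys announced so far. These choices respect heap order.

The most recently created live nodes have the largest live keys. We may therefore *discard* any number of the most recently created live nodes, declaring them dead, without changing a key or violating the invariant.

The explorer cannot stop while there is a tip and there are fewer than $n$ live nodes. In that situation we could place an infinite path under the tip, with keys between the live and the dead ones, and make all other unannounced keys large. The $n$-th smallest key would lie on this path, and we could choose it to differ from the output.

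*2) A Recursive Game:* A *game* starts at a tip $x$ and prescribes the adversary's choices in $H_x$. It always keeps a tip in $H_x$. When it ends there is exactly one, called its *exit*. The *size* of a game is the number of live nodes that it has created and not discarded. Its *cost* is the number of moves into nodes of $H_x$ while it lasts. We count the initial arrival at the root as one move.

**Lemma II.2.** *Let $f_j=1+j/30$ and $b_j=8\cdot15^j\,j!$. For each $j\ge0$ there is a game of order $j$ that discards only nodes it has created and whose size never exceeds $b_j$. If it ends, its size is positive and its cost is at least $f_j$ times its size.*

*Proof.* For $j=0$, wait until $x$ is visited and make one child live. That child is the exit.

For $j\ge1$, write $b=b_{j-1}$ and $f=f_{j-1}$, so that $1\le f\le j$. When $x$ is visited, make both children live. Each begins an *arm*. An arm starts with a path of $b/4$ live nodes, each created as a tip when its parent is visited. The last node of the path starts a subgame of order $j-1$, whose exit starts another, and so on.

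Whenever a subgame ends while both arms are running, apply the first of the following rules that is applicable, if any.

- **(a)** Suppose the live nodes created by the last few subgames of this arm number at least $b$ and are the most recently created live nodes of the whole heap. Discard them. This shuts the arm, since its only tip is among them.
- **(b)** Suppose the completed subgames of both arms have total size at least $12fb$. Shut this arm by no longer treating the exit as a tip.

Once an arm is shut, play the other until one of its subgames next ends. The exit of that subgame is the exit of the game.

Until an arm is shut, the completed subgames have total size below $12fb$. At most two more subgames contribute, each with size at most $b$. So the size of the game never exceeds $b/2+(12f+2)b\le15jb=b_j$.

Now suppose the game ends. Let $S\le14fb$ be the sum of the sizes that its subgames had on completion, including any later discarded. Subgames in one arm are disjoint in time, and the two arms are disjoint in space. By induction, the subgames cost at least $fS$ in total.

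*If rule (a) was used,* the final size is at most $b/2+S-b=S-b/2$. The cost is at least

$$fS=f\Big(S-\frac b2\Big)+\frac{fb}2\ \ge\ f\Big(S-\frac b2\Big)+\frac S{28}\ \ge\ \Big(f+\frac1{30}\Big)\Big(S-\frac b2\Big).$$

*If rule (b) was used,* the final size is $S+b/2$, and $S\ge12fb$. The subgames completed when the rule was applied have total size at least $S-b$. In each arm, divide them greedily into consecutive groups of total size in $[b,2b)$, leaving a remainder smaller than $b$. There are at least $(S-3b)/(2b)$ groups.

Rule (a) did not apply at the end of any group. So between the first and last tip visits of that group, the explorer visited a tip outside the arm. Going out and back, it entered each of the first $b/4-1$ nodes of the arm twice. This takes at least $b/4$ moves, since $b\ge8$. These moves are not counted in any subgame, and they are distinct for different groups. Hence the cost is at least $fS+(S-3b)/8$, and

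$$fS+\frac{S-3b}8-\Big(f+\frac1{30}\Big)\Big(S+\frac b2\Big)=\frac{11S}{120}-\Big(\frac38+\frac f2+\frac1{60}\Big)b\ \ge\ 1.1fb-0.9fb\ >\ 0.$$

In both cases the cost is at least $f_j$ times the size. ∎

*3) Putting the Results Together:* For large $n$, let $j$ be the largest integer with $b_j\le n/3$. Then $j=\Theta(\log n/\log\log n)$. Starting at the root, play games of order $j$ one after another, each from the exit of the last, until the completed games have total size at least $n/3$.

Throughout, there is a tip and there are at most $1+2n/3<n$ live nodes. A correct strategy must therefore complete all of these games. By Lemma II.2 it makes at least $f_jn/3-1$ moves.

Finally, extend the announced keys to a heap in any way. Being deterministic, the strategy makes the same moves on this fixed heap. ∎

## III. Discussion and Conclusions

### A. Implications for Branch-and-Bound

Suppose that some nodes are marked as feasible solutions, that a mark is seen when its node is visited, and that the smallest marked key has an unknown rank $n$. For $t=1,2,4,\dots$, select the $t$-th smallest key and traverse the subtree it defines. Stop when that subtree contains a mark, and return its smallest marked key.

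The last target is below $2n$, and the costs sum geometrically. The optimum is therefore found deterministically with $O(n\log^3n)$ moves and $O(\log^2n)$ words. With randomization, it is found with $O(n\log n)$ expected moves and $O(\log n)$ words.

### B. Remaining Gaps

Theorems I.1 and I.3 show that the deterministic cost of explorable heap selection is $n(\log n)^{\Theta(1)}$. This holds for every memory bound from a sufficiently large multiple of $\log^2n$ up to unlimited memory. We have not determined the exponent, which lies between one and three.

For randomized strategies with logarithmic memory, a factor of order $\log\log n$ separates Theorem I.2 from the lower bound of [3]. Our adversary reacts to the explorer's moves, so it gives no bound for randomized strategies. We do not know whether these can achieve linear cost with unlimited memory.

## Appendix: Auxiliary Material

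### A. Proof of Lemma I.1

By heap order, $T_v(\tau)$ is empty or a connected subtree containing $v$. Adding a node to such a subtree removes one boundary node and creates two. So a subtree with $k$ nodes has $k+1$ boundary nodes.

Run a left-first depth-first walk from $v$, turning back at every key that fails the threshold test. The walk crosses each edge of the subtree and its boundary twice.

No stack is needed. After moving up, the explorer compares the key it has just left with the key of the left child, which tells it where it came from. It recognizes $v$ by its stored key. The walk can thus be suspended for a subroutine and resumed, using $O(1)$ words.

To apply the cap $c$, stop once $c$ nodes have passed the test and climb back to $v$. ∎

### B. Proof of Corollary I.1

Keep an open interval that contains the desired key, initially $(-\infty,U)$. A traversal of cost $O(t)$ lists the keys in it.

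In the deterministic case, feed these keys to the summary of Lemma II.1 with $\varepsilon=1/10$. One more traversal computes the exact ranks of all $O(\log2t)$ retained keys. Either one of them is the desired key, or the interval can be narrowed to hold at most a tenth as many keys as before.

In the randomized case, choose a uniformly random key in the interval and compute its rank. With constant probability this finds the desired key or removes a constant fraction of the candidates.

In both cases $O(\log2t)$ repetitions suffice, in expectation for the second. ∎
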